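\documentclass[reqno,a4paper]{amsart}
\renewcommand{\paragraph}{\subsubsection*}
\usepackage[UKenglish]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{dsfont}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}{Fact}
\renewcommand{\thefact}{\Alph{fact}}
\theoremstyle{remark}
\newtheorem{claim}{Claim}[section]

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Id}{\mathds{1}}
\newcommand{\Gen}[1]{\langle#1\rangle}
\newcommand{\Zcl}[1]{\overline{#1}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\VV}{\mathbf{V}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[The Zariski Closure via a Congruence Subgroup]{On Computing the Zariski Closure of a Matrix Group via a Congruence Subgroup}
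\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nosan, Pouly, Schmitz, Shirmohammadi, and Worrell proved that the Zariski closure of a finitely generated group of rational matrices can be computed in elementary time. We give a short proof of their theorem from textbook facts. A single reduction modulo a small prime replaces the structure theory and the quotient constructions of the original argument. The bounds improve as well. The degree of the equations and the running time both drop from a tower of exponentials to a single exponential, and both are polynomial in fixed dimension.
\end{abstract}
\maketitle

\section{Introduction}

The Zariski closure of a matrix group records all the polynomial identities that hold among the entries of its elements. It has a finite description, and it supports effective computation even when membership in the group itself is undecidable. Derksen, Jeandel, and Koiran~\cite{DJK05} showed how to compute it from a finite set of generators. Their algorithm is used to decide the strict threshold problem for quantum automata~\cite{BJKP05} and to find the strongest polynomial invariants of affine programs~\cite{HOPW18}.

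That algorithm came without a complexity bound. Nosan, Pouly, Schmitz, Shirmohammadi, and Worrell~\cite{NPSSW22} supplied one by a different method. Call $\max(|u|,|v|)$ the \emph{height} of a reduced fraction $u/v$, write $\exp^k$ for $k$-fold exponentiation, and take exponentials and logarithms in base~$2$. For a finite set $S\subseteq\GL_n(\QQ)$ with entries of height at most~$h$, they show that the vanishing ideal of $\Gen S$ has a basis of degree at most
\begin{equation}\label{eq:old}
  D_0:=(\log h)^{2^{|S|^{\exp^6(\mathrm{poly}(n))}}},
\end{equation}
with $\exp^3$ in place of $\exp^6$ when all elements of the closure are semisimple. Their main theorem is that such a basis can be computed in time $2^{D_0}$.\footnote{We quote the corrected arXiv version. Formula~\eqref{eq:old} degenerates for very small parameters, and we read it with $h\ge4$ and $|S|\ge2$. Our own bounds need no such convention.} We know of no other proof of an elementary bound.

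\subsection{Contributions}
We give a simpler proof, which also yields stronger statements. Throughout, $S\subseteq\GL_n(\QQ)$ is a non-empty finite set of matrices with entries of height at most~$h$, and
\[
  b:=n+|S|+\lceil\log h\rceil .
\]
All constants implied by $O(\cdot)$ are absolute and effective.

\paragraph{Degree Bound}
The bulk of the work is a bound on the generators of the ideal.

\begin{restatable}[Degree bound]{theorem}{thdegree}\label{th:degree}
The vanishing ideal of $\Gen S$ is generated by polynomials with rational coefficients and of degree at most $b^{O(n^5)}$.
\end{restatable}

\noindent
By Example~\ref{ex:lower}, the exponent must grow at least linearly in~$n$.

Most of the proof in~\cite{NPSSW22} is spent on constructing a well-behaved subgroup whose index depends on $n$ alone. Our starting point is that this uniformity is not needed. The final bound has to depend on $\log h$ in any case, so the index may do so too. We can therefore take the subgroup of matrices that are congruent to the identity modulo a small prime. The same congruence bounds the heights of products of eigenvalues from below, so that a pigeonhole argument can replace Masser's theorem on multiplicative relations. Section~\ref{sub:compare} compares the two proofs.

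\paragraph{Complexity of Computing the Zariski Closure}
As in~\cite{NPSSW22}, linear algebra turns the degree bound into an algorithm.

\begin{restatable}[Main result]{theorem}{thmain}\label{th:main}
There is a deterministic algorithm that, given $S$, computes a finite basis of the vanishing ideal of $\Gen S$ in $b^{O(n^7)}$ bit operations.
\end{restatable}

\noindent
For $h\ge4$ we have $b\le(\log h)^{1+\log(n+|S|+1)}$. Hence Theorems~\ref{th:degree} and~\ref{th:main} imply the main theorem of~\cite{NPSSW22} and both of its degree bounds.

\subsection{Overview}
We fix notation, state the standard facts that we use, and outline the proof.

\subsubsection{Algebraic Geometry}
Let $K:=\overline{\QQ}$ and $m:=n^2+1$. For $X\subseteq K^m$, we write $\Zcl X$ for its Zariski closure and $\II(X)\subseteq K[x_1,\dots,x_m]$ for its vanishing ideal. The zero set of an ideal $J$ is $\VV(J)$. Besides the Nullstellensatz and the basic properties of dimension, we need two facts.

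\begin{fact}[Noether normalisation {\cite[Ch.~5, Ex.~16]{AM69}}]\label{f:noether}
If $C\subseteq K^m$ is closed and irreducible of dimension at most $k$, then some linear map $K^m\to K^k$ restricts to a finite morphism on~$C$. This restriction has finite fibres, and it maps closed sets to closed sets of the same dimension.
\end{fact}

\begin{fact}[Jacobian criterion]\label{f:jacobi}
Suppose that $\VV(J)$ is irreducible of dimension~$r$, and that at each of its points some $m-r$ members of $J$ have linearly independent gradients. Then $J=\II(\VV(J))$. (The localisations of $K[x_1,\dots,x_m]/J$ at its maximal ideals are regular, hence domains~\cite[Thm.~11.22, Lem.~11.23]{AM69}, so $J$ is radical.)
\end{fact}

\subsubsection{Matrix Groups}
Following~\cite{NPSSW22}, we regard $\GL_n(K)$ as a closed subset of $K^m$ by means of $g\mapsto(g,1/\det g)$. Left multiplication by a fixed matrix of $\GL_n(K)$ then extends to a \emph{linear} automorphism of~$K^m$, so it preserves the degrees of polynomials. The closure of a subgroup is again a subgroup. We write $\Id$ for the identity matrix.

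\begin{fact}[Jordan decomposition {\cite[Sec.~4.4]{Bor91}}]\label{f:jordan}
Every $g\in\GL_n(K)$ factors as $g=g_sg_u$, where $g_s$ is diagonalisable and has the same eigenvalues as $g$, the matrix $g_u-\Id$ is nilpotent, and $g_s,g_u\in\Zcl{\Gen g}$.
\end{fact}

\begin{fact}[Diagonal groups {\cite[Prop.~8.2]{Bor91}}]\label{f:diag}
A closed subgroup of the group of invertible diagonal matrices is cut out in that group by the relations $x_1^{k_1}\cdots x_n^{k_n}=1$, with $k_i\in\ZZ$, that hold among its diagonal entries.
\end{fact}

\begin{fact}[Schreier's Lemma {\cite[Lem.~4.2.1]{Ser03}}]\label{f:schreier}
In a group generated by $\Sigma=\Sigma^{-1}$, a subgroup of index at most $N$ is generated by those of its elements that are products of at most $2N$ members of~$\Sigma$. (Choose coset representatives of length less than~$N$.)
\end{fact}

\subsubsection{Heights}
The \emph{Weil height} of an element $\alpha$ of a number field $F$ is
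\[
  \hgt(\alpha):=\sum_v \frac{[F_v:\QQ_v]}{[F:\QQ]}\,\log\max(1,|\alpha|_v).
\]
Here $v$ ranges over the absolute values of $F$ that extend the usual or a $p$-adic absolute value of~$\QQ$. The weights of the extensions of any one absolute value sum to~$1$. The Weil height does not depend on $F$, and for $\alpha,\beta\in K^\times$ and $k\in\ZZ$ it satisfies~\cite[Sec.~1.5]{BG06}
\begin{equation}\label{eq:ht}
  \hgt(\alpha\beta)\le\hgt(\alpha)+\hgt(\beta),\qquad
  \hgt(\alpha^k)=|k|\hgt(\alpha),\qquad
  \hgt(\alpha-1)\le\hgt(\alpha)+1 .
\end{equation}

\subsubsection{Main Argument (Section~\ref{sec:main})}
For a prime $p$, let $\ZZ_{(p)}$ be the ring of rationals whose denominators are prime to~$p$. We write $g\equiv\Id\pmod p$ if $g=\Id+pA$ for some matrix $A$ over~$\ZZ_{(p)}$. There is a prime $p$, polynomially bounded in~$b$, modulo which $\Gen S$ can be reduced. The kernel of this reduction has index at most $p^{n^2}$, so it is generated by words of length at most $2p^{n^2}$. We bound the ideal of the kernel, and then multiply together the ideals of its cosets.

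The bound for the kernel comes from two lemmata about the following notion. For an integer $E\ge1$, an \emph{$E$-curve} is a map $\gamma\colon K^\times\to\GL_n(K)$ such that $\gamma(1)=\Id$ and each of the $m$ coordinates of $\gamma(t)$ is a Laurent polynomial in $t$ with exponents in $[-E,E]$. Its \emph{points} are the matrices~$\gamma(t)$.

\subsubsection{Congruence Lemma (Section~\ref{sec:cong})}
The first lemma factors each generator of the kernel along curves.

\begin{restatable}[Congruence Lemma]{lemma}{lemcong}\label{lem:cong}
Let $p\ge5$ be a prime, let $B\ge1$ be an integer, and put $E:=n(nB)^n$. Suppose that $g\in\GL_n(\QQ)$ satisfies $g\equiv\Id\pmod p$ and that its eigenvalues have Weil height at most~$B$. Then $g$ is a product of points of $E$-curves that lie in $\Zcl{\Gen g}$.
\end{restatable}

\subsubsection{Curve-Generated Groups (Section~\ref{sec:curves})}
The second lemma passes from curves to equations. Its bound does not depend on the number of curves.

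\begin{restatable}[Curve Lemma]{lemma}{lemcurves}\label{lem:curves}
Let $H$ be the closure of the subgroup of $\GL_n(K)$ generated by the points of a family of $E$-curves. Then $\II(H)$ is generated by polynomials of degree at most $d:=(2mE)^m$.
\end{restatable}

\section{Congruence Lemma}\label{sec:cong}

This section concerns a single matrix.

\lemcong*

\begin{proof}
Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $g$, and let $\Lambda\le K^\times$ be the group that they generate.

\begin{claim}\label{cl:gap}
Every $\mu\in\Lambda$ other than $1$ has $\hgt(\mu)>1$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:gap}]
Let $v$ be any extension of the $p$-adic absolute value to $\QQ(\lambda_1,\dots,\lambda_n)$. Each $(\lambda_i-1)/p$ is an eigenvalue of a matrix over $\ZZ_{(p)}$, hence integral over $\ZZ_{(p)}$, so $|\lambda_i-1|_v\le1/p$. By the ultrametric inequality, the condition $|x-1|_v\le1/p$ defines a multiplicative group. Thus $|\mu-1|_v\le1/p$ for every such~$v$. Keeping only these $v$ in the sum that defines the height, and then using~\eqref{eq:ht}, we get
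\[
  2<\log p\le\hgt\bigl((\mu-1)^{-1}\bigr)=\hgt(\mu-1)\le\hgt(\mu)+1 .\qedhere
\]
\end{proof}

Roots of unity have height $0$, so $\Lambda$ is torsion-free. Fix an isomorphism $\varepsilon\colon\ZZ^\rho\to\Lambda$, where $\rho\le n$, and write $\lambda_i=\varepsilon(a_i)$ with $a_i\in\ZZ^\rho$.

\begin{claim}\label{cl:minors}
Any $\rho$ of the vectors $a_1,\dots,a_n$ have a determinant of absolute value at most $(nB)^\rho$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:minors}]
Call the vectors $u_1,\dots,u_\rho$. We may assume that they are linearly independent. The absolute value of their determinant is then the number of integer points in the parallelepiped $[0,1)u_1+\dots+[0,1)u_\rho$. Cutting $[0,1)$ into $nB$ equal half-open intervals divides the parallelepiped into $(nB)^\rho$ cells. Two integer points of one cell differ by a vector $w=\sum_jc_ju_j$, with rational $c_j$ such that $|c_j|<1/(nB)$. If $k\ge1$ is a common denominator of the~$c_j$, then \eqref{eq:ht} gives
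\[
  k\hgt(\varepsilon(w))=\hgt\Bigl(\prod_j\varepsilon(u_j)^{kc_j}\Bigr)\le\sum_jk|c_j|B\le k .
\]
Hence $w=0$ by Claim~\ref{cl:gap}. So each cell holds at most one integer point.
\end{proof}

By Fact~\ref{f:jordan}, it suffices to factor $g_s$ and $g_u$ separately.

We start with $g_s$. If $\rho=0$, then $g_s=\Id$ and there is nothing to do. Otherwise, number the eigenvalues so that $\Delta:=\det(a_1,\dots,a_\rho)\ne0$, and let $e_{ij}\in\ZZ$ be the same determinant with $a_j$ replaced by~$a_i$. By Cramer's rule,
\begin{equation}\label{eq:cramer}
  a_i=\sum_{j=1}^\rho e_{ij}\,\frac{a_j}{\Delta}\qquad(1\le i\le n).
\end{equation}
Work in a basis in which $g_s=\diag(\lambda_1,\dots,\lambda_n)$, and define
\[
  \gamma_j(t):=\diag(t^{e_{1j}},\dots,t^{e_{nj}})\qquad(1\le j\le\rho).
\]
In the original basis, the entries of $\gamma_j(t)$ are linear combinations of the $t^{e_{ij}}$, and the last coordinate is $t^{-\sum_ie_{ij}}$. So $\gamma_j$ is an $E$-curve by Claim~\ref{cl:minors}.

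If $\prod_i\lambda_i^{k_i}=1$, then $\sum_ik_ia_i=0$, and so $\sum_ik_ie_{ij}=0$ by linearity of the determinant. Thus $\gamma_j(t)$ satisfies every multiplicative relation that $g_s$ does, and Fact~\ref{f:diag} shows that $\gamma_j$ lies in $\Zcl{\Gen{g_s}}\subseteq\Zcl{\Gen g}$. As $K^\times$ is divisible, $\varepsilon$ extends to a homomorphism $\QQ^\rho\to K^\times$. Put $t_j:=\varepsilon(a_j/\Delta)$. Applying $\varepsilon$ to~\eqref{eq:cramer} gives $\lambda_i=\prod_jt_j^{e_{ij}}$, that is, $g_s=\gamma_1(t_1)\cdots\gamma_\rho(t_\rho)$.

For $g_u$, define
\[
  \gamma_0(t):=\sum_{k=0}^{n-1}\binom{t-1}{k}(g_u-\Id)^k .
\]
This matrix is unipotent and its entries have degree less than $n$ in $t$, so $\gamma_0$ is an $E$-curve. For positive integers $t$ we have $\gamma_0(t)=g_u^{t-1}$. These $t$ are dense in $K^\times$, so $\gamma_0$ lies in $\Zcl{\Gen{g_u}}\subseteq\Zcl{\Gen g}$. Finally, $g_u=\gamma_0(2)$.
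\end{proof}

\section{Curve-Generated Groups}\label{sec:curves}

We now parametrise a group by a short product of curves, and find equations for it by counting monomials.

\lemcurves*

\begin{proof}
Let $r:=\dim H$, so that $r\le m-1$. For a sequence $\gamma_1,\dots,\gamma_\ell$ of curves in the family, let $X\subseteq H$ be the closure of the image of
\[
  \Phi\colon(K^\times)^\ell\to H,\qquad\Phi(t_1,\dots,t_\ell):=\gamma_1(t_1)\cdots\gamma_\ell(t_\ell).
\]
The set $X$ is irreducible. Since every curve passes through $\Id$, appending a curve either leaves $X$ unchanged or increases its dimension. Start from the empty sequence, with $X=\{\Id\}$, and append curves for as long as one of them increases the dimension. This stops with $\ell\le r$. At that stage $X\gamma(t)\subseteq X$ for every point $\gamma(t)$ of every curve in the family, and equality holds by comparing dimensions. So $X$ contains the group generated by these points, and $X=H$. In particular, $H$ is irreducible.

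\begin{claim}\label{cl:relation}
For any $z_0,\dots,z_r\in K[x_1,\dots,x_m]$ of degree at most $1$, there is a non-zero polynomial $P$ of degree at most $d$ such that $P(z_0,\dots,z_r)$ vanishes on~$H$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:relation}]
Put $e:=(2mE)^r$. Compose with $\Phi$ the $(e+1)^{r+1}$ products $z_0^{k_0}\cdots z_r^{k_r}$ in which $0\le k_i\le e$. The results are Laurent polynomials in $t_1,\dots,t_\ell$ with exponents in $[-meE,meE]$. They lie in a space of dimension
\[
  (2meE+1)^\ell\le(2mE)^r(e+1)^r<(e+1)^{r+1},
\]
so they are linearly dependent. As the image of $\Phi$ is dense in $H$, a dependence gives the required $P$, of degree at most $me\le d$.
\end{proof}

Let $J$ be the ideal generated by the members of $\II(H)$ of degree at most~$d$. By Fact~\ref{f:jacobi}, the next two claims give $J=\II(H)$.

\begin{claim}\label{cl:zeros}
$\VV(J)=H$.
\end{claim}

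\begin{proof}[Proof of Claim~\ref{cl:zeros}]
Let $a\in K^m\setminus H$, and let $C$ be the closure of the cone $\{t(x-a):t\in K,\ x\in H\}$. It is irreducible of dimension at most $r+1$, so by Fact~\ref{f:noether} some linear map $\pi\colon K^m\to K^{r+1}$ is finite on~$C$. The set $C\cap\ker\pi$ is finite and stable under scaling, so it equals $\{0\}$. Hence $\pi(H-a)$ is closed, irreducible of dimension $r$, and does not contain~$0$. It is thus a hypersurface, whose ideal is generated by one polynomial $P$, and $P(0)\ne0$. Claim~\ref{cl:relation}, applied to the components of $\pi(x-a)$, provides a non-zero multiple of $P$ of degree at most~$d$. So $\deg P\le d$, and $P(\pi(x-a))$ is a member of $J$ that does not vanish at~$a$.
\end{proof}

\begin{claim}\label{cl:gradients}
At each point of $H$, some $m-r$ members of $J$ have linearly independent gradients.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:gradients}]
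Number the coordinates so that $x_1,\dots,x_r$ are algebraically independent on~$H$. For each $j>r$, choose a non-zero $P_j\in\II(H)\cap K[x_1,\dots,x_r,x_j]$ of least degree. Then $\deg P_j\le d$ by Claim~\ref{cl:relation}. The polynomial $P_j$ must involve $x_j$, so $\partial P_j/\partial x_j$ is non-zero and of smaller degree, and hence is not in $\II(H)$. As $H$ is irreducible, these $m-r$ derivatives are all non-zero at some point $a\in H$. Since $\partial P_j/\partial x_i=0$ for distinct $i,j>r$, the gradients of the $P_j$ are independent at~$a$.

For any other point $a'\in H$, left multiplication by $a(a')^{-1}$ is a linear automorphism of $K^m$ that preserves $H$ and sends $a'$ to~$a$. Composing the $P_j$ with it gives members of $J$ whose gradients are independent at~$a'$.
\end{proof}

\noindent
Lemma~\ref{lem:curves} follows.
\end{proof}

\section{Degree and Complexity Bounds}\label{sec:main}

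It remains to choose the prime and apply the two lemmata.

\thdegree*

\begin{proof}
Put $\Gamma:=\Gen S$ and $\Sigma:=S\cup S^{-1}$. Let $q$ be the least common denominator of the entries of the matrices in~$\Sigma$. Let $M\ge2$ bound $q$ and the norm (the largest absolute row sum) of each integer matrix $qs$, for $s\in\Sigma$. By Cramer's rule we can take $\log M\le b^{O(1)}$.

Let $p$ be the least prime that does not divide $6q$. Then $p\ge5$, and the product of the primes below $p$ divides~$6q$. By Chebyshev's estimate~\cite[Thm.~414]{HW79} this product is at least $2^{cp}$ for an absolute $c>0$, so $p\le b^{O(1)}$. Since $\Gamma\subseteq\GL_n(\ZZ_{(p)})$, reduction modulo $p$ is a homomorphism on~$\Gamma$. Its kernel
\[
  \Gamma_p:=\{g\in\Gamma: g\equiv\Id\pmod p\}
\]
has index at most $N:=p^{n^2}\le b^{O(n^2)}$. Let $H:=\Zcl{\Gamma_p}$.

By Fact~\ref{f:schreier}, $\Gamma_p$ has a set of generators $g$ that are each a product of $k\le2N$ members of~$\Sigma$. For such a $g$, the matrix $q^kg$ is integral and has norm at most~$M^k$. If $\lambda$ is an eigenvalue of $g$, then $q^k\lambda$ is therefore an algebraic integer whose conjugates all have modulus at most~$M^k$. Thus
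\[
  \hgt(\lambda)\le\hgt(q^k\lambda)+k\hgt(q)\le2k\log M\le B:=\lceil4N\log M\rceil\le b^{O(n^2)} .
\]
By Lemma~\ref{lem:cong}, each of these generators is a product of points of $E$-curves lying in~$H$, where $E=n(nB)^n\le b^{O(n^3)}$. The points of these curves generate a group between $\Gamma_p$ and~$H$. So, by Lemma~\ref{lem:curves}, $\II(H)$ is generated in degree at most $d=(2mE)^m\le b^{O(n^5)}$.

The closure $\Zcl\Gamma$ is a union of at most $N$ distinct cosets $g_iH$. Left multiplication is linear, so each $\II(g_iH)$ is also generated in degree at most~$d$. The cosets are closed and disjoint, so their ideals are pairwise comaximal by the Nullstellensatz. Hence
\[
  \II(\Gamma)=\bigcap_i\II(g_iH)=\prod_i\II(g_iH)
\]
is generated in degree at most $Nd\le b^{O(n^5)}$. Finally, the members $f$ of $\II(\Gamma)$ of degree at most $Nd$ are the solutions of the linear equations $f(g)=0$, for $g\in\Gamma$. These equations have rational coefficients, so their solution space has a rational basis.
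\end{proof}

The algorithm is that of M\"uller-Olm and Seidl~\cite{MOS04}, which is also the one used in~\cite{NPSSW22}. We spell it out in order to count bit operations.

\thmain*

\begin{proof}
Let $D:=b^{cn^5}$, where $c$ is a fixed integer large enough for Theorem~\ref{th:degree}. The number of monomials of degree at most $D$ in $m$ variables is $L\le(D+1)^m\le b^{O(n^7)}$. For $g\in\Gamma$, let $\nu(g)\in\QQ^L$ be the vector of their values at~$g$. Since left multiplication is linear, for each $s\in\Sigma$ there is a linear map $R_s$ such that $\nu(sg)=R_s\nu(g)$ for all~$g\in\Gamma$.

Start with $W:=\{\Id\}$. While there are $s\in\Sigma$ and $w\in W$ such that $\nu(sw)$ is outside the span of $\nu(W)$, add $sw$ to~$W$. This happens fewer than $L$ times. At the end, the span contains $\nu(\Id)$ and is stable under every $R_s$, so it is the span of $\nu(\Gamma)$. Its orthogonal complement consists of the coefficient vectors of the rational members of $\II(\Gamma)$ of degree at most~$D$. Output a basis of this complement. By Theorem~\ref{th:degree}, it generates $\II(\Gamma)$.

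Every matrix examined is a product of at most $L$ members of $\Sigma$, so the entries of its vector have $(bDL)^{O(1)}$ bits. We perform $O(|S|L^2)$ rank computations and one kernel computation, each in polynomial time~\cite[Sec.~3.3]{Sch86}. The total cost is $(bDL)^{O(1)}\le b^{O(n^7)}$.
\end{proof}

\section{Discussion}

\subsection{Dependence on the Dimension and Height}
An example in~\cite{NPSSW22} needs degree $\log h$ in dimension~$2$. Chaining copies of it shows that Theorem~\ref{th:degree} is sharp up to the power of $n$ in the exponent.

\begin{example}\label{ex:lower}
Let $n\ge2$ and $h=2^a$ for an integer $a\ge1$. For $1\le i<n$, let $g_i$ be the diagonal matrix with $2$ in position $i$, with $2^{-a}$ in position $i+1$, and with $1$ elsewhere. A relation $x_1^{k_1}\cdots x_n^{k_n}=1$ holds on $\Gamma:=\Gen{g_1,\dots,g_{n-1}}$ exactly when $(k_1,\dots,k_n)$ is an integer multiple of $(a^{n-1},\dots,a,1)$. So $\Gamma$ is not dense in the diagonal group, and any basis of $\II(\Gamma)$ has a member $f$ that restricts to a non-zero Laurent polynomial on that group. Its exponents lie in $[-\deg f,\deg f]$. By the linear independence of characters, two of its monomials agree on~$\Gamma$. Therefore $\deg f\ge\frac12(\log h)^{n-1}$. For $a=n$, this is $b^{\Omega(n)}$.
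\end{example}

\subsection{Related Work on the Proof of Nosan et al.}\label{sub:compare}
We keep the outer frame of~\cite{NPSSW22}: pass to a subgroup of finite index, apply Schreier's Lemma, take the union of the cosets, and finish by linear algebra. The difference lies in the subgroup.

Building on Hrushovski~\cite{Hru02} and Feng~\cite{Fen15}, Nosan et al.\ first bound the closed subgroup generated by the unipotent elements and represent the quotient by it as a matrix group. They then intersect maximal tori, represent a second quotient, and bound its order as a finite group of rational matrices. The two representations account for most of the tower in~\eqref{eq:old}. The degree bound further requires Masser's theorem~\cite{Mas88}, Dub\'e's bound for Gr\"obner bases~\cite{Dub90}, and Galois descent. The present proof needs neither that structure theory nor these three tools, and it never leaves dimension~$n$.

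Reduction modulo a prime is discussed in the last appendix of~\cite{NPSSW22}. There it is applied to the successive quotients that arise in the algorithm of~\cite{DJK05}, and the size of the prime is hard to control. We reduce only once, and we reduce the input matrices themselves.

An index that depends on $n$ alone has a second use in~\cite{NPSSW22}, where it bounds the length of chains of algebraic groups. We do not reprove that separate result.

\subsection{Related Work on the Ingredients}
The individual steps are adaptations of classical arguments, and our contribution is their combination. That congruence subgroups are torsion-free goes back to Minkowski. That their eigenvalues generate torsion-free groups is Borel's \emph{neatness}~\cite[\S17]{Bor69}. Claim~\ref{cl:gap} quantifies neatness by the familiar method of deriving a lower bound on heights from a congruence; see, e.g.,~\cite{AD00,Sil12}. Passing from such a lower bound to small exponents by the geometry of numbers, as in Claim~\ref{cl:minors}, is the idea behind~\cite{LvdP83,Mas88}. The treatment of a cyclic group through its Jordan decomposition and multiplicative relations follows~\cite{DJK05}.

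The greedy product in Section~\ref{sec:curves} is the standard argument for groups generated by irreducible sets~\cite[Prop.~2.2]{Bor91}. It is applied to unipotent curves in~\cite{Fen15,NPSSW22}. Claims~\ref{cl:zeros} and~\ref{cl:gradients} specialise to groups the projection argument which shows that the ideal of a smooth irreducible affine variety is generated in degree at most the degree of the variety~\cite{Mum70,BJS04}.

\subsection{Related Work on Algorithms}
Amzallag, Minchenko, and Pogudin~\cite{AMP22} obtain a single exponential degree bound for a toric envelope, which contains the given group but is in general larger. De Graaf~\cite{dG25} computes the closure through its Lie algebra, without a complexity bound. For the orbit of a vector under a single matrix, Ait El Manssour, Kenison, Shirmohammadi, and Varonka~\cite{AKSV25} compute the closure in polynomial space, and in polynomial time in fixed dimension. For finitely generated matrix \emph{monoids} the closure is computable~\cite{HOPW18}, but an elementary bound is listed as open in~\cite{AGLSW26}.

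\end{document}
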